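\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{exam}[prop]{Example}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\ld}{\lambda}
\newcommand{\ba}{\backslash}
\newcommand{\cS}{\mathcal S}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\tr}{\operatorname{tr}}

\title[Laplace spectrum and representation equivalence]{Laplace spectrum and representation equivalence of hyperbolic three-manifolds}
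\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask how much of the regular representation $L^2(\G\ba G)$ is determined by the spectrum on functions of a closed orientable hyperbolic $3$-manifold $\G\ba X$, where $G$ is the isometry group of $X$.
We prove that all of it is determined when the traces of $\G$ are algebraic integers generating a field of degree at least four with no proper subfield other than $\Q$.

We then treat a wider class. It contains all arithmetic manifolds, congruence or not, and all manifolds with integral traces whose invariant trace field meets $\R$ only in $\Q$.
For two isospectral manifolds in this class, the spectra on any homogeneous vector bundle differ by at most finitely many arithmetic progressions of spectral parameters. They do not differ at all if the traces satisfy a congruence, which can always be arranged in a finite cover.
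The proofs combine the trace formula with bounds for greatest common divisors of $S$-units.
\end{abstract}

\maketitle

\section{Introduction}

Let $X=G/K$ be hyperbolic $3$-space, with full isometry group $G$, and let $G_0=\PSL_2(\C)$ be the identity component of $G$.
By a \emph{lattice} we mean a discrete, cocompact, torsion-free subgroup $\G$ of $G_0$.
Then $\G\ba X$ is a closed orientable manifold and
$$
L^2(\G\ba G)=\sum_{\pi\in\widehat G}n_\G(\pi)\,H_\pi .
$$
Two lattices are \emph{representation equivalent} if they have the same multiplicities $n_\G(\pi)$.
Their quotients are then $\tau$-isospectral for every $\tau\in\widehat K$, that is, the Laplace operators on the associated homogeneous bundles have the same spectrum.
The word \emph{isospectral} alone will refer to functions.

Pesce \cite{Pe2} showed that the spectrum on functions determines $n_\G(\pi)$ for spherical $\pi$.
Lauret, Miatello and Rossetti \cite[Thm.~1.5]{LMR} showed that the spectra on $q$-forms, $q\le p$, determine $n_\G(\pi)$ for all $\pi$ that occur in those forms.
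In dimension three these results reach two of the infinitely many series in $\widehat G$.
Whether the remaining multiplicities are also determined is a recurrent question (see \cite{Pe1}, \cite{Ke}, \cite[Questions~8.10, 8.11]{LL}).

The answer is negative for lens spaces \cite{LMR2}.
It is positive for hyperbolic $2$-orbifolds, by Doyle and Rossetti \cite{DR}, who conjectured the same in dimension three.
Bartel and Page \cite{BP} then found arithmetic $3$-orbifolds that are isospectral but not $1$-isospectral, and others that are $p$-isospectral for all $p$ but not representation equivalent.
Their analysis concerns the orbifolds of Vign\'eras and uses Hecke operators, which are not available for a general lattice.
In dimension three, the recent converse to Vign\'eras' construction of Katz and McReynolds \cite[Thm.~B]{KM} takes the complex lengths as a separate hypothesis.

Our first result is a positive answer under a condition on the trace field.

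\begin{thm}\label{thm:primitive}
Let $\G$ be a lattice whose traces are algebraic integers.
Assume that the field they generate has degree at least $4$ and has no subfield other than $\Q$ and itself.
Then every closed Riemannian manifold isospectral to $\G\ba X$ is isometric to $\G'\ba X$ for a lattice $\G'$ that is representation equivalent to $\G$.
With suitable orientations, the two manifolds have the same complex length spectrum.
\end{thm}

For these manifolds, the spectrum on functions therefore determines the $p$-spectra, the Betti numbers, and the lengths of closed geodesics with their multiplicities.
The last point was left open in \cite{Ke}.
The hypotheses pass to finite covers.
The condition on subfields holds whenever the degree is prime or the Galois group is the full symmetric group.
Example~\ref{exam:eight} gives a nonarithmetic manifold to which the theorem applies.

Our second result describes how the converse can fail.
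For $1\ne\g\in\G$ with length $\ell$ and holonomy angle $\theta$, put
$$
\ld(\g)=e^{\ell+i\theta},\qquad t(\g)=\ld(\g)+\ld(\g)^{-1}=\tr(\g^2).
$$
We call $\ld(\g)$ the \emph{multiplier} of $\g$.
The numbers $t(\g)$ generate the invariant trace field $k\subset\C$.
A place of $k$ is \emph{bounded} if every multiplier has absolute value $1$ at every extension of that place to $\Qb$.
We shall use the following condition.
\begin{enumerate}
\item[(R)] Every place of $k\cap\R$, except the one given by the inclusion in $\R$, lies below a bounded place of $k$.
\end{enumerate}
It depends only on the commensurability class.
It holds for every arithmetic lattice, since such a lattice has only one unbounded place.
It also holds whenever the traces are algebraic integers and $k\cap\R=\Q$.

The nonspherical irreducible unitary representations of $G_0$ are the principal series $\pi_{j,r}$, with $j\ge1$ and $r\in\R$.
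Given two lattices, let $\delta_j(r)$ be the multiplicity of $\pi_{j,r}$ plus that of $\pi_{j,-r}$ in $L^2(\G_1\ba G_0)$, minus the same sum for $\G_2$.

\begin{thm}\label{thm:general}
Let $\G_1,\G_2$ be lattices with isospectral quotients, and assume that $\G_1$ satisfies {\rm(R)}.
Then there are $N\ge1$ and algebraic units $\ld_1,\dots,\ld_m$, $m\ge0$, with the following properties.
\begin{enumerate}
\item[(i)] We have $|\ld_i|>1$, and every Galois conjugate of $\ld_i$ has modulus $1$ or $|\ld_i|^{\pm1}$.
\item[(ii)] The two manifolds have the same number of closed geodesics with multiplier in $\{\ld,\bar\ld\}$, unless $\ld=\eta\ld_i^n$ with $\eta^N=1$ and $n\ge1$.
\item[(iii)] For every $j\geq 1$ we have $\delta_j=f_1+\dots+f_m$, where $f_i$ has discrete support and period $2\pi/\log|\ld_i|$.
\end{enumerate}
In particular, for each $\tau\in\widehat K$, the two $\tau$-spectra differ in $O(E^{1/2})$ of their eigenvalues below $E$.
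\end{thm}

The total number of eigenvalues below $E$ has order $E^{3/2}$.
By Kelmer \cite[Thm.~1]{Ke}, a difference $o(E^{1/2})$ in every series already forces representation equivalence.
Bartel and Page \cite[Thm.~C]{BP} proved the bound $O(E^{1/2})$ for Vign\'eras pairs.
Thus isospectrality alone forces the kind of difference seen in their examples, also for noncongruence and nonarithmetic groups satisfying (R).

\begin{coro}\label{coro:level}
In the setting of Theorem~\ref{thm:general}, suppose that there is a rational prime $q\ge5$ with $t(\g)\equiv2\pmod q$ for all $\g\in\G_1\smallsetminus\{1\}$.
Then $\G_1$ and $\G_2$ are representation equivalent.
Every lattice satisfying {\rm(R)} has a subgroup of finite index with this property.
\end{coro}

The method is as follows.
At each length, isospectrality gives one linear relation among the multiplicities of the possible holonomies.
If one of these relations is nontrivial, so is the relation at the $p$-th multiple of that length, for every large prime $p$.
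Prime multiples were also used in \cite{DR}.
We show that the multiplicities in these relations are divisible by very large integers.
The prime geodesic theorem then restricts the Galois conjugates of the multipliers, and the competing holonomies can only differ by roots of unity.

We do not settle the question for all closed hyperbolic $3$-manifolds.
Remark~\ref{rem:limit} explains where (R) is needed.

\section{General setting and preliminaries}\label{sec:prelim}

\subsection{The trace formula}
For $1\neq\g\in\G$, let $n(\g)$ be the largest $n$ such that $\g$ is an $n$-th power in $\G$.
Put $m_\G(\ld)=\sum 1/n(\g)$, the sum being over the conjugacy classes with multiplier $\ld$.
For two lattices with isospectral quotients, set
$$
\mu=m_{\G_1}-m_{\G_2},\qquad \nu(\ld)=\mu(\ld)+\mu(\bar\ld),\qquad \cS=\{\ld:\nu(\ld)\ne0\}.
$$
We use the Selberg trace formula in the form given in \cite{SW} and \cite[\S1]{Ke}.
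Its spherical case shows that the two manifolds have the same volume and the same set of lengths, and that
\begin{equation}\label{eq:relation}
\sum_{|\ld|=u}\frac{\nu(\ld)}{|\ld-1|^2}=0\qquad\text{for every }u>1 .
\end{equation}
For $j\ge1$, $g\in C_c^\infty(\R)$ and $\widehat g(r)=\int g(x)e^{irx}dx$, it gives
\begin{equation}\label{eq:trace}
\sum_{r\in\R}\delta_j(r)\,\widehat g(r)=\sum_{\ld=e^{\ell+i\theta}\in\cS}\frac{\nu(\ld)\,\ell\cos(j\theta)}{|\ld+\ld^{-1}-2|}\,\big(g(\ell)+g(-\ell)\big).
\end{equation}
The terms coming from the identity and from the trivial representation have cancelled, and both sides vanish for odd $g$.
By Weyl's law, $\sum_{|r|\le T}|\delta_j(r)|=O_j(T^3)$.

An isometry reversing orientation interchanges $\pi_{j,r}$ and $\pi_{j,-r}$, and $L^2(\G\ba G)$ is induced from $L^2(\G\ba G_0)$.
Hence \emph{if $\cS$ is empty, then $\G_1$ and $\G_2$ are representation equivalent}.

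The prime geodesic theorem holds with a power saving \cite{Sa}.
Therefore, for some $\epsilon_0>0$,
\begin{equation}\label{eq:pgt}
\nu(\ld)=O(|\ld|^{2-\epsilon_0}).
\end{equation}

\subsection{Trace fields}
We refer to \cite[Ch.~3]{MR} for the following facts.
A lattice $\G$ can be conjugated so that its entries are algebraic, and we always assume this done.
The field $k$ is a nonreal number field and depends only on the commensurability class.
The subgroup $\G^{(2)}$ generated by squares has finite index, and its preimage in $\SL_2(\C)$ spans a quaternion algebra over $k$.

Only finitely many places of $k$ are unbounded.
Every $\g$ is conjugate to a word of length $O(\log|\ld(\g)|)$ in fixed generators.
So the absolute logarithmic Weil height $h$ satisfies
\begin{equation}\label{eq:height}
h(\ld(\g))=O(\log|\ld(\g)|).
\end{equation}
We write $c$ for complex conjugation.
The next lemma is a simple case of the method of generic elements of Prasad and Rapinchuk \cite{PR}.

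\begin{lemma}\label{lem:generic}
Let $\G,\G'$ be lattices such that every length of $\G'$ is a length of $\G$, and let $k'$ be the invariant trace field of $\G'$.
Every coset of a finite index subgroup of $\G'$ contains a coset $Y$ of a finite index subgroup with the following property.
For each $\g'\in Y$, the number $t(\g')$ generates $k'$, and $\ld(\g')$ or its complex conjugate is a multiplier of $\G$.
\end{lemma}

\begin{proof}
Let $F$ be a Galois number field containing the entries of both groups.
Choose $\sigma_1=1,\sigma_2=c,\dots,\sigma_d\in\Gal(F/\Q)$ restricting to the $d$ embeddings of $k'$.
Let $\mathfrak P$ be a prime of $F$ above a large, completely split rational prime $p$.
By strong approximation \cite{We}, the reductions of $\sigma_1,\dots,\sigma_d$ modulo $\mathfrak P$ map the given subgroup onto $\PSL_2(\F_p)^d$.

Choose an element of this product whose traces $a_1,\dots,a_d$ have distinct squares, with $a_1^2-4$ a nonsquare and $a_2^2-4$ a nonzero square.
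Let $Y$ be its preimage in the given coset, and let $\g'\in Y$.
Then $t(\g')$ has $d$ distinct conjugates, so it generates $k'$.

Let $z'$ be a square root of $\ld(\g')$.
A Frobenius element $\phi\in\Gal(\Qb/F)$ at $\mathfrak P$ inverts $z'$ and fixes $\bar z'$.
There is a square root $z$ of a multiplier of $\G$ with $z\bar z=z'\bar z'$.
Applying $\phi$ gives $\bar z'/z'=z^{\pm1}\bar z^{\pm1}$.
The left side has modulus one, so it equals $\bar z/z$ or $z/\bar z$.
Hence $z'^2$ equals $z^2$ or $\bar z^2$.
\end{proof}

\begin{prop}\label{prop:fields}
Let $\G_1,\G_2$ be lattices with the same set of lengths.
After replacing $\G_2$ by its complex conjugate if necessary, the following hold.
\begin{enumerate}
\item[(i)] The groups have the same invariant trace field $k$, and every place bounded for $\G_1$ is bounded for $\G_2$.
\item[(ii)] If $k\ne\bar k$ and the traces of $\G_1$ lie in $k$, then so do those of $\G_2$.
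\item[(iii)] If $q$ is a rational prime and $t\equiv2\pmod q$ on $\G_1$, then the same holds on $\G_2$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) By Lemma~\ref{lem:generic}, each of the two fields is contained in the other or in its complex conjugate.
So we may assume that they are equal.

Let $Y=g\Delta\subset\G_2$ be a coset as in the lemma.
Say that an absolute value $w$ of $\Qb$ is of the first kind if it lies above a place bounded for $\G_1$, and of the second kind if $w\circ c$ does.
Each $\g\in Y$ satisfies $|\tr\g|_w\le2$ either for all $w$ of the first kind, or for all $w$ of the second kind.
If $k\ne\bar k$, the first alternative always holds, because $t(\g)$ generates $k$.

Suppose that $\G_2$ is unbounded at some $w_1$ of the first kind.
If $k=\bar k$, suppose also that it is unbounded at some $w_2$ of the second kind; otherwise put $w_2=w_1$.
Let $\|\cdot\|_i$ be the operator norm for $w_i$, and note that $\|a^{-1}\|_i=\|a\|_i$ on $\SL_2$.
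By Zariski density there are $g_1,\dots,g_7\in Y$ such that any four of them are linearly independent matrices.
For $a\in\Delta$, four of the numbers $\tr(g_sa)$ have absolute value at most $2$ for the same $w_i$.
Thus there is $C\geq1$ with
$$
\min(\|a\|_1,\|a\|_2)\le C\qquad\text{for all }a\in\Delta.
$$
Take $a,b\in\Delta$ with $\|a\|_1>C^2$ and $\|b\|_2>C^2$.
Then $\|a\|_2\le C$ and $\|b\|_1\le C$, so both norms of $ab$ exceed $C$.
This is a contradiction.

Hence $\G_2$ is bounded at all $w$ of the first kind, or else $k=\bar k$ and it is bounded at all $w$ of the second kind.
In the latter case we replace $\G_2$ by its complex conjugate.

(ii) By the lemma, each coset of $\G_2^{(2)}$ contains an element $\g$ whose multiplier is a multiplier of $\G_1$.
Then $\tr\g\in k^\times$, and $\g=(\g^2+1)/\tr\g$ lies in the quaternion algebra of $\G_2$.
So the whole coset lies in that algebra and has traces in $k$.

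(iii) By (i), the traces of $\G_2$ are integral at the primes above $q$.
Locally at those primes $\G_2$ therefore spans an order, and $t$ is constant modulo $q$ on the cosets of a subgroup of finite index.
Now apply the lemma to each coset.
\end{proof}

\subsection{Diophantine tools}\label{subsec:dioph}
Let $F$ be a number field, and let $S$ be a finite set of places containing the archimedean ones.
For a nonzero ideal $\fa$ of the ring of $S$-integers, put $\fn(\fa)=\log N\fa/[F:\Q]$.
We write $\fn(\alpha)$ and $\fn(\alpha,\beta)$ for the ideals generated by one or two elements.
We shall need three known results.

\begin{enumerate}
\item[(D1)] (Linear forms in logarithms; see \cite[Ch.~3, 4]{EG}.)
There is $C$ such that $|\alpha-1|_v\ge(2+h(\alpha))^{-C}$ for all $v\in S$ and all $S$-units $\alpha\ne1$.
By the product formula, $\fn(\alpha-1)=h(\alpha)+O(\log(2+h(\alpha)))$.
\item[(D2)] (Corvaja and Zannier \cite{CZ}.)
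For every $\epsilon>0$ and all multiplicatively independent $S$-units $\alpha,\beta$,
$$
\fn(\alpha-1,\beta-1)\le\epsilon\max(h(\alpha),h(\beta))+O_\epsilon(1).
$$
\item[(D3)] (Hadamard quotient theorem \cite{vdP}, \cite{Ru}.)
An \emph{exponential polynomial} is a sequence $\sum_s P_s(n)\alpha_s^n$ with $P_s\in\C[n]$ and $\alpha_s\in\C^\times$.
If the quotient of two exponential polynomials is defined for all $n\ge1$ and takes its values in a finitely generated ring, then it is an exponential polynomial.
\end{enumerate}

\section{Geodesics of the same length}\label{sec:length}

For the rest of the paper $\G_1$ satisfies (R), the quotients by $\G_1$ and $\G_2$ are isospectral, and $\G_2$ is normalized as in Proposition~\ref{prop:fields}.
The goal of this section is Proposition~\ref{prop:torsion}.

\begin{defi}
A number $\ld$ with $|\ld|>1$ is \emph{admissible} if $\ld+\ld^{-1}\in k$ and $\ld$ has absolute value $1$ above every place of $k$ that is bounded for $\G_1$.
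Its \emph{character} $\chi:\Gal(\Qb/k)\to\{\pm1\}$ is defined by $\sigma\ld=\ld^{\chi(\sigma)}$.
\end{defi}

The multipliers of both groups are admissible.
So for each $\ld\in\cS$, either $\ld$ or $\bar\ld$ is admissible.
For arithmetic groups, statements like the next lemma go back to \cite{CHLR}.

\begin{lemma}\label{lem:partners}
Two admissible numbers with the same modulus and the same character differ by a root of unity.
If $u$ is the modulus of an admissible number, there are a Galois number field $F$ and a constant $B$ such that, for every $n\ge1$, the admissible numbers of modulus $u^n$ lie in $F$ and there are at most $B$ of them.
\end{lemma}

\begin{proof}
Let $\zeta$ be the quotient of the two numbers, and put $y=\zeta+\zeta^{-1}$.
The characters agree, so $y\in k$.
Since $|\zeta|=1$, we have $y\in k\cap[-2,2]$.
By (R), $y$ is integral at every finite place of $k\cap\R$ and lies in $[-2,2]$ at every archimedean place.
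By Kronecker's theorem, $\zeta$ is a root of unity.

Let $F$ be the normal closure of $k(u^2)$, and let $\ld$ be admissible of modulus $u^n$.
An automorphism over $F$ sends $\ld$ to $\ld^{\pm1}$ and $\bar\ld$ to $\bar\ld^{\pm1}$, and it fixes $\ld\bar\ld=u^{2n}$.
Both signs must be $+$, so $\ld\in F$.
Finally, $\Gal(F/k)$ has finitely many characters and $F$ has finitely many roots of unity.
\end{proof}

Let $\ld$ be algebraic with $|\ld|>1$.
Two of its conjugates have the same height.
Hence they are multiplicatively dependent exactly when their quotient or their product is a root of unity.
Choose one conjugate in each dependence class, say $\ld^{(1)},\dots,\ld^{(e)}$, where $e=e(\ld)$, and put
$$
A(\ld)=\sum_{i=1}^e\big|\log|\ld^{(i)}|\big| .
$$
The Galois group permutes the classes transitively.
By the product formula, $2h(\ld)$ is the normalized sum of $\big|\log|\ld|_v\big|$ over all places.
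Thus
\begin{equation}\label{eq:A}
e(\ld)\,h(\ld)\ge\tfrac12A(\ld),\quad\text{with equality if and only if $\ld$ is a unit.}
\end{equation}

\begin{lemma}\label{lem:four}
Let $\ld,\ld'$ be admissible numbers of modulus $\exp\ell$, with $A(\ld)<4\ell$ and $A(\ld')<4\ell$.
Then $\ld'/\ld$ or $\ld'/\bar\ld$ is a root of unity.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:partners} we may assume that the characters are different.
Let $x,x'$ be the images of $\ld,\ld'$ in $\Qb^\times\otimes\Q$, written additively, and let $V$ be the span of their conjugates.
Give $V$ a Galois invariant inner product.
The function $\log|\cdot|$ defines a linear form $\varphi$ on $V$ with $\varphi\circ c=\varphi$.
The number $A(\ld)$ is the sum of $|\varphi|$ over the distinct pairs $\pm\sigma x$.
We must show that $x'=cx$.

Equality of the moduli gives $s:=x+cx=x'+cx'\ne0$.
Normalize the inner product so that $\langle s,s\rangle=2$; then $\langle x,s\rangle=\langle x',s\rangle=1$.
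Choose $\sigma\in\Gal(\Qb/k)$ with $\sigma x=\varepsilon x$ and $\sigma x'=-\varepsilon x'$, where $\varepsilon=\pm1$.
Then $\langle x,x'\rangle=0$, and hence $\langle cx,x'\rangle=1$.
In particular $cx\ne\pm x$.
Put
$$
y=-\varepsilon\,\sigma cx,\qquad y'=\varepsilon\,\sigma cx' .
$$
Applying $\sigma$ to $cx'-cx=x-x'$ gives $y+y'=x+x'$.
So $\varphi(y)+\varphi(y')=2\ell$.

We claim that $\varphi(y)\ge\ell$ implies $y=cx$.
By invariance,
$$
\langle y,x'\rangle=\langle cx,x'\rangle=1,\qquad\langle y,x\rangle=-\langle cx,x\rangle .
$$
In particular $y\ne\pm x$.
Also $y\ne-cx$ and $cy\ne-y$, because $\varphi(y)>0$.
If $y\ne cx$ and $cy\ne y$, then $x,cx,y,cy$ are distinct up to sign, and $A(\ld)\ge4\ell$.

If $cy=y$, then $\langle y,s\rangle=2\langle y,x'\rangle=2$ and $\langle y,s\rangle=2\langle y,x\rangle$.
Hence $\langle cx,x\rangle=-1$, and
$$
\langle y,y\rangle=\langle x,x\rangle=\langle x,s\rangle-\langle x,cx\rangle=2.
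$$
It follows that $y=s$.
Then $x,cx,y$ contribute $\ell,\ell,2\ell$, and again $A(\ld)\ge4\ell$.
This proves the claim.

Symmetrically, $\varphi(y')\ge\ell$ implies $y'=cx'$.
One of the two inequalities holds.
It forces $\varphi(y)=\varphi(y')=\ell$, so both hold.
Therefore $cx+cx'=x+x'$, and together with $x+cx=x'+cx'$ this gives $x'=cx$.
\end{proof}

\begin{lemma}\label{lem:iterates}
\begin{enumerate}
\item[(i)] Let $\ell>0$ be a rational multiple of a length.
There is $N_0\ge1$ such that $n(\g)$ divides $nN_0$ for every $\g\in\G_1\cup\G_2$ of length $n\ell$, $n\geq1$.
\item[(ii)] If $\ld\in\cS$, then $\ld^p\in\cS$ for every sufficiently large prime $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The degree of $\exp(2\ell')$ is bounded as $\ell'$ runs over all lengths.
If $\ell'=(a/b)\ell$ in lowest terms, then $\exp(2\ell/b)$ lies in the field generated by $\exp(2\ell)$ and $\exp(2\ell')$.
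So it has bounded degree, while its height is $h(\exp(2\ell))/b>0$.
By Northcott's theorem, $b$ is bounded.
Thus all lengths in $\Q\ell$ lie in $N_0^{-1}\Z\ell$ for some $N_0$.
Apply this to the primitive root of $\g$.

(ii) A class with multiplier $\ld^p$ and $p\nmid n(\g)$ contributes a $p$-integral number to $m_{\G_i}(\ld^p)$.
If $p\mid n(\g)$, then $\g=\g_1^p$ for a unique $\g_1$, and $n(\g)=p\,n(\g_1)$.
The quotient $\ld(\g_1)/\ld$ is a $p$-th root of unity of bounded degree, so it equals $1$ for large $p$.
The same applies to $\bar\ld$.
Hence $\nu(\ld^p)-\nu(\ld)/p$ is $p$-integral.
For large $p$ the rational number $\nu(\ld)$ is a $p$-adic unit, so $\nu(\ld^p)\ne0$.
\end{proof}

Put $\kappa(\ld)=2$ if $\ld/\bar\ld$ is a root of unity, and $\kappa(\ld)=1$ otherwise.
The following lower bound is the main step.

\begin{prop}\label{prop:divisibility}
If $\ld\in\cS$, then as $p\to\infty$ through the primes,
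$$
\log|\nu(\ld^p)|\ge\kappa(\ld)\,e(\ld)\,h(\ld)\,p-o(p).
$$
\end{prop}

\begin{proof}
Take $F$ as in Lemma~\ref{lem:partners} for $u=|\ld|$.
Choose a Galois stable set $S$ such that all admissible numbers in $F$ are $S$-units.
Let $\alpha_1=\ld^p,\alpha_2,\dots,\alpha_b$ represent, up to complex conjugation, the elements of $\cS$ of modulus $u^p$.
Then $b\le B$, and $h(\alpha_i)=O(p)$ by \eqref{eq:height}.
By Lemma~\ref{lem:iterates}, relation \eqref{eq:relation} can be written as
$$
\sum_{i=1}^b\frac{c_i}{D_i}=0,\qquad D_i=(\alpha_i-1)(\bar\alpha_i-1),\quad c_i\in\Z,
$$
where $c_1\neq0$ is $pN_0\nu(\ld^p)$ or twice this number.
So $D_1$ divides $c_1D$ in the ring of $S$-integers, where $D=D_2\cdots D_b$.

Let $\alpha\in\{\alpha_1,\bar\alpha_1\}$ and $\beta\in\{\alpha_i,\bar\alpha_i\}$ with $i>1$.
If $\alpha$ and $\beta$ are multiplicatively independent, then $\fn(\alpha-1,\beta-1)=o(p)$ by (D2).
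If they are dependent, then $\beta=\eta\alpha$ for a root of unity $\eta\ne1$ in $F$, because $|\alpha|=|\beta|>1$.
In that case the ideal $(\alpha-1,\beta-1)$ contains $\eta-1$ and has bounded norm.
We conclude that $\fn(D_1,D)=o(p)$.

Put $\Pi=\ld^p-1$ if $\kappa(\ld)=1$, and $\Pi=D_1$ if $\kappa(\ld)=2$.
The ideal $\fa=(\Pi)(\Pi,D)^{-1}$ contains $c_1$.
By (D1),
$$
\fn(\fa)=\kappa(\ld)h(\ld)p-o(p).
$$
Since $c_1$ is rational, it lies in every Galois conjugate of $\fa$.
Choose $\sigma_1,\dots,\sigma_e\in\Gal(F/\Q)$ with $\sigma_i\ld=\ld^{(i)}$.
For $i\ne i'$, (D2) gives
$$
\fn(\sigma_i\fa+\sigma_{i'}\fa)\le\fn(\sigma_i\Pi,\sigma_{i'}\Pi)=o(p).
$$
Comparing valuations one prime at a time, we obtain
$$
\log|c_1|\ge\fn\Big(\bigcap_i\sigma_i\fa\Big)\ge\sum_i\fn(\sigma_i\fa)-\sum_{i<i'}\fn(\sigma_i\fa+\sigma_{i'}\fa)=e\,\fn(\fa)-o(p).
$$
This is the required bound.
\end{proof}

\begin{prop}\label{prop:torsion}
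If $\ld,\ld'\in\cS$ have the same modulus, then $\ld'/\ld$ or $\ld'/\bar\ld$ is a root of unity.
For every $\ld\in\cS$ there is a root of unity $\eta$ with $\eta\ld\in\cS\smallsetminus\{\ld,\bar\ld\}$.
\end{prop}

\begin{proof}
Let $\ld\in\cS$ and $\ell=\log|\ld|$.
Proposition~\ref{prop:divisibility} and \eqref{eq:pgt} give $e(\ld)h(\ld)\le(2-\epsilon_0)\ell$.
So $A(\ld)<4\ell$ by \eqref{eq:A}.
After complex conjugation we may assume that $\ld$ and $\ld'$ are admissible, and Lemma~\ref{lem:four} gives the first assertion.

Relation \eqref{eq:relation} cannot involve only the pair $\{\ld,\bar\ld\}$.
Since $\cS$ is stable under complex conjugation, the second assertion follows from the first.
\end{proof}

\section{Representation equivalent case}\label{sec:equivalent}

We now exclude the roots of unity in Proposition~\ref{prop:torsion}, under the hypotheses of Corollary~\ref{coro:level} and of Theorem~\ref{thm:primitive}.

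\begin{proof}[Proof of Corollary~\ref{coro:level}]
Let $v$ be a valuation of $\Qb$ with $v(q)=1$.
By Proposition~\ref{prop:fields}~(iii) and the identity $(\ld-1)^2=\ld(\ld+\ld^{-1}-2)$, every $\ld\in\cS$ satisfies $v(\ld-1)\ge\frac12$.
If $\ld$ and $\eta\ld$ are both in $\cS$, then $v(\eta-1)\ge\frac12$.
But a root of unity $\eta\ne1$ has $v(\eta-1)\le1/(q-1)<\frac12$.
By Proposition~\ref{prop:torsion}, $\cS$ is empty.

For the last assertion, choose a prime $q\geq5$ at which all entries of the lattice are integral, and take the kernel of reduction modulo $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:primitive}]
The invariant trace field $k$ is nonreal, so it is the whole field generated by the traces.
Moreover $k\cap\R=\Q$, $k\ne\bar k$, and $k$ contains no quadratic field.
In particular $\G_1=\G$ satisfies (R).

A closed manifold isospectral to $\G\ba X$ is a connected hyperbolic $3$-manifold \cite{Ta}, and it has the same set of lengths.
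Suppose that it is not orientable.
Then the invariant trace field $k'$ of its orientation cover satisfies $k'=\bar k'$.
By Lemma~\ref{lem:generic}, $k'$ is contained in $k$ or $\bar k$, hence equals one of them.
This contradicts $k\ne\bar k$.
So the manifold is $\G_2\ba X$ for a lattice $\G_2$.
By Proposition~\ref{prop:fields} we may assume that the traces of $\G_2$ lie in $k$.

If $T$ and $\bar T$ both lie in $k$, then $T+\bar T$ and $T\bar T$ are rational, and so $T\in\Q$.
Consequently, if $\ld$ and $\bar\ld$ are both admissible, then $\ld$ is real.
Thus $\nu(\ld)$ equals $\mu(\ld)$ or $2\mu(\ld)$ for every admissible $\ld$.
It suffices to prove that $\mu=0$.

Suppose not.
Let $\alpha_1,\dots,\alpha_b$ be the numbers of some fixed modulus at which $\mu\ne0$, and put $\ld=\alpha_1$.
By \eqref{eq:relation}, $b\ge2$.
By Proposition~\ref{prop:torsion}, $\alpha_i/\ld$ or $\alpha_i/\bar\ld$ is a root of unity.
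In the second case some power of $\ld$ is admissible together with its complex conjugate, hence is real.
So in all cases $\alpha_i=\eta_i\ld$ with $\eta_i$ a root of unity, and all the $\alpha_i$ have the same character $\chi$.

Choose square roots $z_i$ of the $\alpha_i$.
The numbers $z_i+z_i^{-1}$ are traces, so $\sigma z_i=z_i^{\chi(\sigma)}$ for $\sigma\in\Gal(\Qb/k)$.
Hence the root of unity $\omega_i=z_i/z_1$ satisfies $\omega_i+\omega_i^{-1}\in k\cap\R=\Q$.
For $i>1$ its order is therefore $3$, $4$ or $6$, and $\chi$ is the quadratic character attached to $\Q(\omega_i)$.
Since $\sqrt3\notin k$, all these fields equal a single field $L=\Q(\sqrt{-D})$, with $D=1$ or $3$.
The numbers $\eta_i=\omega_i^2$ are then all square roots of $1$ or all cube roots of $1$.
In particular $b\le3$.

Consider the rational function
$$
f(Z)=\sum_{i=1}^b\mu(\alpha_i)\,\frac{\eta_iZ+1}{\eta_iZ-1}\in L(Z).
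$$
It has exactly $b$ poles, all simple.
The real part of $(\alpha+1)/(\alpha-1)$ is $(|\alpha|^2-1)/|\alpha-1|^2$.
So \eqref{eq:relation} says that $f(\ld)$ is purely imaginary.
Also $\sigma f(\ld)=\chi(\sigma)f(\ld)$ for $\sigma\in\Gal(\Qb/k)$.
Therefore $f(\ld)/\sqrt{-D}\in k\cap\R=\Q$.
It follows that $\ld$ has degree at most $3$ over $L$.

As $L\not\subset k$, the element $t=\ld+\ld^{-1}$ of $k$ has degree at most $3$ over $\Q$.
Hence $t$ is rational, and $t^2>4$.
Now $(\ld-\ld^{-1})\sqrt{-D}$ lies in $k$, and its square $-D(t^2-4)$ is a negative rational number.
This is impossible, because $k$ contains no quadratic field.
\end{proof}

\begin{exam}\label{exam:eight}
Let $M$ be the hyperbolic manifold obtained by $1/2$-surgery on the figure-eight knot, and lift its holonomy to $\SL_2(\C)$.
Let $s$ be the trace of the longitude; note that $s\ne\pm2$.
The surgery relation shows that the meridian has trace $s^2-2$, and that its square has trace $w=s^4-4s^2+2$.
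The standard equations for this knot (see \cite{Ri}, \cite{CCGLS}) give $s=w^2-w-4$.
They also show that all traces are integer polynomials in $s$ and in a root of $y^2-(w-3)y-(w-3)$.

After removing the factor $s+2$, we find that $s$ is a root of
$$
P(s)=s^2(s-2)(s^2-1)(s^2-3)-1 .
$$
Modulo $2$ this is $s^7+s^3+1$, which is irreducible.
The discriminant of the equation for $y$ is $(w-3)(w+1)=(s^3-2s)^{-2}$.
So the traces are algebraic integers and generate $\Q(s)$, a field of degree $7$.
Since $P(2)<0$, the polynomial $P$ has a real root larger than $2$, and hence $M$ is not arithmetic.
Theorem~\ref{thm:primitive} applies to $M$ and to all its finite covers.
\end{exam}

\section{General case}\label{sec:general}

We return to an arbitrary lattice $\G_1$ satisfying (R).
We first confine $\cS$ to one number field.
This lets us use the temperedness of the representations $\pi_{j,r}$ to improve \eqref{eq:pgt}.

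\begin{lemma}\label{lem:onefield}
The set $\cS$ is contained in the group of $S$-units of a Galois number field $F$, for a finite set $S$.
\end{lemma}

\begin{proof}
Let $F_0$ be a Galois number field containing the traces of both groups, and let $\ld\in\cS$.
By Proposition~\ref{prop:torsion}, $\eta\ld\in\cS$ for some root of unity $\eta\ne1$.
Write $\ld=z^2$ and $\eta=\omega^2$.
Then $z+z^{-1}$ and $\omega z+(\omega z)^{-1}$ lie in $F_0$.
So $\omega$ has degree at most $4$ over $F_0$, and there are finitely many possibilities for it.
Since $\omega\ne\pm1$, the two equations can be solved linearly for $z$, and $z\in F_0(\omega)$.
Finally, only finitely many places are unbounded.
\end{proof}

\begin{lemma}\label{lem:tempered}
For $\ld\in\cS$ we have $|\nu(\ld^p)|\le p^{O(1)}|\ld|^p$ as $p\to\infty$ through the primes.
\end{lemma}

\begin{proof}
Put $\ell=\log|\ld|$.
Let $\ld'\in\cS$ have length $\ell'$ with $0<|\ell'-p\ell|\le1$.
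Then $\ld'\bar\ld'/(\ld\bar\ld)^p$ is an $S$-unit of height $O(p)$, different from $1$.
By (D1), $|\ell'-p\ell|\ge p^{-C}$ for a constant $C$.

Fix $\psi\in C_c^\infty(-1,1)$ with $\psi(0)=1$, and apply \eqref{eq:trace} to $g(x)=\psi(p^C(x-p\ell))$.
By Weyl's law the left side is $O_j(p^{2C})$.
Let $\alpha_s=\exp(p\ell+i\theta_s)$, $1\leq s\le b$, represent the elements of $\cS$ of this modulus up to complex conjugation, with $\alpha_1=\ld^p$ and $b\le B$.
Let $a_s$ be the sum of $\nu(\alpha)/|\alpha+\alpha^{-1}-2|$ over $\alpha\in\{\alpha_s,\bar\alpha_s\}$.
We have shown that
$$
\Big|\sum_{s=1}^b a_s\cos(j\theta_s)\Big|\le p^{O(1)}\qquad\text{for }1\le j<B .
$$
For $j=0$ the sum vanishes, by \eqref{eq:relation}.

For $s\ne s'$, (D1) gives
$$
2\,|\cos\theta_s-\cos\theta_{s'}|=|\alpha_s/\alpha_{s'}-1|\,|\alpha_s/\bar\alpha_{s'}-1|\ge p^{-O(1)} .
$$
Every polynomial in $\cos\theta$ of degree less than $B$ is a combination of the functions $\cos(j\theta)$, $0\le j<B$.
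Lagrange interpolation therefore yields $|a_1|\le p^{O(1)}$, as asserted.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
(i) and (ii).
Let $\ld\in\cS$ and $\ell=\log|\ld|$.
By \eqref{eq:A}, Proposition~\ref{prop:divisibility} and Lemma~\ref{lem:tempered},
$$
\tfrac12\kappa(\ld)A(\ld)\le\kappa(\ld)e(\ld)h(\ld)\le\ell .
$$
The dependence classes of $\ld$ and $\bar\ld$ alone contribute $\ell$ to the left side.
So equality holds throughout.
Thus $\ld$ is a unit, and every conjugate of $\ld$ has modulus $1$ or $|\ld|^{\pm1}$.

The vector $(\log|\sigma\ld|)_{\sigma\in\Gal(F/\Q)}$ is therefore a positive multiple of a vector with entries $0,\pm1$.
There are finitely many such rays, and the logarithms of the units of $F$ form a discrete group.
Hence
\begin{equation}\label{eq:rays}
\cS\subset\{\eta\ld_i^n:\ \eta^N=1,\ n\ge1,\ 1\le i\le m\}
\end{equation}
for units $\ld_i$ as in (i).
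We may take the list of the $\ld_i$ stable under complex conjugation.
Replacing them by suitable roots, we may also assume that any two of the numbers $\log|\ld_i|$ are equal or incommensurable.

The number of primitive classes with multiplier $\ld$ is
$$
m_\G(\ld)-\sum_{n\ge2}\frac1n\,\#\{\text{primitive classes }\g:\ld(\g)^n=\ld\}.
$$
The set in \eqref{eq:rays} is closed under positive powers.
Induction on the length now proves (ii) for primitive geodesics, and hence for all geodesics.

\smallskip
(iii).
Fix $j\geq1$, and let $\ell_1,\dots,\ell_{m'}$ be the distinct values of $\log|\ld_i|$.
Write the right side of \eqref{eq:trace} as $\sum_x b(x)g(x)$.
The even function $b$ is supported on the nonzero multiples of the $\ell_a$.
Fix $a$, and put
$$
Q(x)=\prod_{a'\ne a}\big(e^{2\pi ix/\ell_{a'}}-1\big).
$$
Then $Qb$ is supported on $\ell_a\Z$, and $Q(n\ell_a)\ne0$ for $n\ne0$.

By \eqref{eq:trace}, $Qb$ is the Fourier transform of a finite combination $\delta'$ of translates of $\delta_j$.
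Since $e^{2\pi ix/\ell_a}-1$ annihilates $Qb$, the function $\delta'$ has period $2\pi/\ell_a$.
Its support is discrete.
Poisson summation gives
$$
Q(n\ell_a)\,b(n\ell_a)=P(n)\qquad(n\in\Z),
$$
where $P$ is a finite combination of sequences $\alpha^n$ with $|\alpha|=1$.

Let $u=\exp\ell_a$, and define the exponential polynomial
$$
E(n)=\prod u^{-n}(\eta\ld_i^n-1)(\bar\eta\bar\ld_i^n-1).
$$
The product is over the pairs $(\eta,i)$ with $\eta^N=1$ and $|\ld_i|=u$; let $M$ be their number.
Every denominator $|\ld+\ld^{-1}-2|$ occurring in $b(n\ell_a)$, $n\geq1$, is one of these factors.
By Lemma~\ref{lem:iterates}~(i), the numbers $n\nu(\ld)$ with $|\ld|=u^n$ have bounded denominators.
So $E(n)b(n\ell_a)=E(n)P(n)/Q(n\ell_a)$ takes its values in a finitely generated ring.
By (D3), it is an exponential polynomial $Z(n)$.

In the identity $Q(n\ell_a)Z(n)=E(n)P(n)$, compare the terms whose bases have modulus $u^M$.
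The corresponding part of $E(n)$ is $u^{Mn}$.
We obtain $Q(n\ell_a)Z_a(n)=P(n)$, where $Z_a$ is an exponential polynomial with bases of modulus one.
The coefficients of $Z_a$ are constant, as one sees from the highest power of $n$, since $Q(n\ell_a)\ne0$ for $n\ge1$.
Thus $b(n\ell_a)=Z_a(n)$ for all $n\ne0$.

By Poisson summation again,
$$
\sum_{n\in\Z}Z_a(n)g(n\ell_a)=\sum_rf_a(r)\,\widehat g(r),
$$
where $f_a$ has discrete support and period $2\pi/\ell_a$.
Formula \eqref{eq:trace} now shows that the atomic measure with masses $\delta_j(r)-\sum_af_a(r)$ is a multiple of Lebesgue measure.
Hence it vanishes, and (iii) follows.

\smallskip
Finally, fix $\tau\in\widehat K$.
By \cite[Prop.~2.4]{LMR}, the $\tau$-spectrum involves the spherical representations and the $\pi_{j,r}$ for finitely many $j$.
The representations $\pi_{j,r}$ and $\pi_{j,-r}$ contribute equally, to the eigenvalue $1+r^2-j^2$.
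By (iii), $\sum_{|r|\le T}|\delta_j(r)|=O_j(T)$, which gives the last assertion.
\end{proof}

\begin{rem}\label{rem:limit}
Condition (R) enters only through Lemma~\ref{lem:partners}.
Without it, a quadratic extension of $k$ may contain admissible numbers of the same modulus whose quotient has infinite order.
The number of terms in \eqref{eq:relation} at the length $p\ell$ may then grow like a power of $p$, and (D2) no longer controls the common divisors in Proposition~\ref{prop:divisibility}.
Our arguments give no answer for those manifolds.
They also do not show that the two lattices in Theorem~\ref{thm:primitive} are commensurable.
\end{rem}

\end{document}
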